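\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Th}{\Theta}
\newcommand{\meas}{\mathrm{meas}}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}
\newcommand{\prova}{\noindent{\it Proof. }}
\newcommand{\EP}{\hfill\rule{2mm}{2mm}\vspace{0.2cm}}

\begin{document}

\title{\bf Failure of global reducibility for Diophantine\\
skew-product flows with three frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge3$ we construct a one-parameter family of $C^\infty$
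skew-product flows on $\TTT^d\times{\rm SL}(2,\RRR)$, over a
Diophantine base flow, which for a large measure set of parameters has
bounded solutions and is not reducible, even measurably. Hence the
almost everywhere alternative between reducibility and positive
Lyapunov exponent, which holds for $d=2$, is false for $d\ge3$ in the
smooth category. The examples include Schr\"odinger operators with
absolutely continuous spectrum and no Bloch waves. The proof is a
multiscale construction, in which each resonance generates the next one.
\end{abstract}

\section{Introduction}\label{sec:1}

We study the equation
\begin{equation}\label{eq:1.1}
\dot x=\big(\la A+\chi(\la)V(\theta+\om t)N\big)x,\qquad
A=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
N=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\end{equation}
where $\la\in[a,b]$, $\om\in\RRR^d$, $\theta\in\TTT^d=(\RRR/2\pi\ZZZ)^d$,
$V$ is a real function on $\TTT^d$, and $\chi$ is real-analytic and
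has no zeros in $[a,b]$. For $\chi=1$ this is a system of the type
considered by Gentile \cite{G}. For $\chi=1/\la$, $a>0$ and
$x=(y,\dot y/\la)$, it is the Schr\"odinger equation
\begin{equation}\label{eq:1.2}
-\ddot y+V(\theta+\om t)\,y=\la^2y .
\end{equation}
The system is \emph{reducible} if a change of variables
$x=B(\theta+\om t)x'$, with $B$ defined on $\TTT^d$ or on a finite
cover, makes its coefficients constant. The vector $\om$ is
\emph{Diophantine} if $|\om\cdot\nu|\ge c|\nu|^{-\tau}$ for some
$c,\tau>0$ and all $\nu\in\ZZZ^d\setminus\{0\}$.

When $V$ is small compared with the arithmetic constants of $\om$, the
number of frequencies plays no role. For analytic $V$ and Diophantine
$\om$, reducibility holds for most $\la$ by Dinaburg and Sinai
\cite{DS}, and for almost all $\la$ by Eliasson \cite{E}. The first
result extends to Bryuno vectors \cite{G}, and there is a local theory
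for finitely differentiable systems as well; see \cite{CG}.

Without smallness, the basic result concerns $d=2$, where the flow
reduces to a cocycle over a rotation of the circle. Avila and Krikorian
\cite{AK} proved that, for almost every parameter, such a cocycle either
has positive Lyapunov exponent or is reducible. Their condition on the
frequency has full measure. Fayad and Krikorian \cite{FK} obtained this
dichotomy for $C^\infty$ cocycles and every Diophantine frequency. An
analytic version for all irrational frequencies was proved in
\cite{AFK}, and transferred to flows in \cite{YZ}.

These proofs use the renormalisation of circle rotations, and the case
$d\ge3$ has remained out of their reach; see the discussions in
\cite{CG,HWZ}. Bourgain \cite{B} showed that for $d\ge3$ the smallness
condition of the local theory must depend on $\om$. Avila and
Jitomirskaya, in work reported in \cite{HWZ}, found super-Liouville
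frequencies for which typical potentials have no absolutely continuous
spectrum. In both examples it is the exponent that becomes positive, so
neither contradicts the dichotomy. We show that the dichotomy itself
fails.

\begin{theorem}\label{thm:1}
Let $d\ge3$, $m\in\mathbb N$ and $\eta>0$. There exist a Diophantine
vector $\om\in\RRR^d$, a function $V\in C^\infty(\TTT^d,\RRR)$ with
$\|V\|_{C^m}<\eta$, and a set $\Lambda\subset[a,b]$ with
$\meas([a,b]\setminus\Lambda)<\eta$, such that the following holds for
all $\la\in\Lambda$ and $\theta\in\TTT^d$. Every solution of
\eqref{eq:1.1} is bounded on $\RRR$ and satisfies
\begin{equation}\label{eq:1.3}
\lim_{T\to\infty}\frac1T\int_0^Te^{-i\ka t}x(t)\,dt=0
\qquad\hbox{for all }\ka\in\RRR .
\end{equation}
For $\la\in\Lambda$ the Lyapunov exponent vanishes, and the system is
not reducible, even with $B$ only measurable.
\end{theorem}

By \eqref{eq:1.3} no nonzero solution is quasi-periodic or almost
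periodic. Energies at which all solutions of \eqref{eq:1.2} are bounded
belong to the essential support of the absolutely continuous spectrum
\cite{Si}. So $\{\la^2:\la\in\Lambda\}$ carries absolutely continuous
spectrum, and there are no Bloch waves at any of its points.

The mechanism is the following. Suppose that the system has been brought
to a rotation with angular velocity $\rho+w(k\cdot\theta)$, where
$\om\cdot k$ is much smaller than $w$. Removing $w$ requires a rotation
by a large angle, and this splits every Fourier mode of a further
perturbation into many sidebands. A perturbation of low degree then acts
like one of very high degree. Two of its sidebands which are both
resonant with $2\rho$ produce, at second order, a new term
$w'(k'\cdot\theta)$, whose size is only polynomially small in $|k'|$.
Thus $\om\cdot k'$ can be much smaller than $w'$ although $\om$ is
Diophantine, and the process can be repeated.

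Slow modulation of a potential was used by Avila \cite{A} to disprove the
Kotani--Last and Schr\"odinger conjectures for ergodic potentials, and
the general plan of successive conjugations goes back to Anosov and Katok
\cite{AnK}. Eliminating non-resonant modes by a fixed point argument is a
device of \cite{HY,KL}. What has to be added here is a two-sided control
of the sidebands through arbitrarily many scales.

Section \ref{sec:2} fixes the scales and Section \ref{sec:3} constructs
$\om$. Section \ref{sec:4} contains a normal form lemma, in norms which
measure how Fourier coefficients are distributed near a resonance. The
induction is carried out in Section \ref{sec:5}, and in Section
\ref{sec:6} we pass to the limit.

Two remarks clarify the scope of the theorem. First, the Diophantine
exponent of $\om$ depends only on $d$, but the constant $c$ depends on
$\eta$. This is why there is no conflict with the local theory. Second,
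our $V$ is not analytic and our $\om$ is not typical. We do not decide
whether the dichotomy holds for analytic $V$ and Diophantine $\om$, or
for Lebesgue almost every $\om$.

\section{Preliminary considerations}\label{sec:2}

We take $d=3$ until the last lines of the paper. We write
$|\nu|=|\nu_1|+|\nu_2|+|\nu_3|$, $\partial=\om\cdot\nabla_\theta$ and
$\sigma={\rm diag}(1,-1)$. As in \cite{G}, conjugation by
$\frac12\left(\begin{smallmatrix}1&-i\\1&i\end{smallmatrix}\right)$
turns $A$ into $i\sigma$ and $N$ into
$-\frac i2\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$,
which from now on we call $N$. The matrix of the system becomes
$F[V]=i\la\sigma+\chi VN$.

For a function $f(\la,\theta)$, holomorphic in $\la$, set
$f^*(\la,\theta)=\overline{f(\bar\la,\theta)}$, $\Re f=(f+f^*)/2$ and
$\Im f=(f-f^*)/2i$. All our systems have the form
\begin{equation}\label{eq:2.1}
i\rho\sigma+G,\qquad G=\begin{pmatrix}ia&f\\f^*&-ia\end{pmatrix},
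\qquad \rho=\rho^*,\quad a=a^*,
\end{equation}
with $\rho$ independent of $\theta$. We say that $B$ \emph{conjugates}
$F$ to $B^{-1}FB-B^{-1}\partial B$. For real $\la$ all conjugations take
values in ${\rm SU}(1,1)$.

\begin{lemma}\label{lem:1}
Given $z$ with $|zz^*|<1$, let
$E=f+2i(\rho+a)z-f^*z^2-\partial z$. The matrix
$U=(1-zz^*)^{-1/2}\left(\begin{smallmatrix}1&z\\z^*&1\end{smallmatrix}\right)$
conjugates \eqref{eq:2.1} to a system of the same form, with $a$ and $f$
replaced by
\[
a-\Im(f^*z)+\frac{\Im(z^*E)}{1-zz^*}\qquad\hbox{and}\qquad\frac{E}{1-zz^*}.
\]
\end{lemma}

\prova If $F$ is the matrix \eqref{eq:2.1}, then
$(F-\partial)(z,1)^T=(E,0)^T+(f^*z-i(\rho+a))(z,1)^T$. Apply $U^{-1}$,
and use that for real $\la$ the diagonal of the new system is imaginary.
\EP

The construction depends on a large integer $K$, on $K_1=K+200+60m$, and
on a small $\de_0>0$. Set
\begin{equation}\label{eq:2.2}
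\de_n=\de_0^{K^n}\quad(n\ge-1),\qquad \Th_n=\de_{n-1}^{-1},\qquad
J_n=\big\lceil\de_n^{-2^nK_1}\big\rceil\quad(n\ge0).
\end{equation}
Thus $J_n^K\le J_{n+1}\le J_n^{2K}$. The constants $C,c>0$, and those
implicit in $\lesssim$ and $\asymp$, depend only on $[a,b]$ and $\chi$.
An exponent written $O(1)$ is bounded by an absolute constant, which does
not depend on $K$ or $n$. We fix $K$ so large that, for the finitely many
such exponents below,
\begin{equation}\label{eq:2.3}
\Th_n^{O(1)}\le\de_n^{-1/100},\qquad\de_n^{-O(1)}\le J_n^{1/100}.
\end{equation}
Then we take $\de_0$ small. In particular $\log J_{n+2}\le\sqrt{\Th_n}$
for all $n$. A quantity is \emph{negligible} at level $n$ if it is
$O(e^{-c\Th_n})$. This property survives multiplication by a fixed power
of $J_{n+2}$.

\section{The frequency vector}\label{sec:3}

Let $\gamma=(\sqrt5-1)/2$ and let $u_i$ be the Fibonacci numbers. Choose
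$i=i_n$ so that $\mu_n:=\gamma^{i}\in(\gamma\de_n^{25},\de_n^{25}]$, and
set $D_n=\lceil\de_n^{-20}\rceil$ and $J_n'=\lfloor\gamma J_n\rfloor$.
Starting from the standard basis $(e_0,e_0',k_0)$ of $\ZZZ^3$, define
bases $(m_n,m_n',k_n)$ and $(e_{n+1},e_{n+1}',k_{n+1})$ by
\begin{equation}\label{eq:3.1}
\begin{gathered}
e_n=u_{i+1}m_n+u_im_n',\qquad e_n'=u_im_n+u_{i-1}m_n',\\
m_n=J_nk_n+k_{n+1},\qquad m_n'=J_n'k_n+e_{n+1},\qquad
k_n=D_ne_{n+1}+e_{n+1}'.
\end{gathered}
\end{equation}
For $\nu=ae_n+a'e_n'+a''k_n$ write $[\nu]_n=|a|+|a'|$ and
$\langle\nu\rangle_n=[\nu]_n+|a''|$. Inverting the first line of
\eqref{eq:3.1} gives
\begin{equation}\label{eq:3.2}
[m_n]_n\asymp[m_n']_n\asymp\mu_n^{-1},\qquad
[m_n'+\gamma^{-1}m_n]_n\lesssim\mu_n .
\end{equation}

\begin{lemma}\label{lem:2}
There is $\om\in(0,1]^3$, with $\om_1=1$, such that the numbers
$\al_n=\om\cdot k_n$ and $\beta_n=\om\cdot e_n$ are positive and
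\[
|\om\cdot e_n'/\beta_n-\gamma|\lesssim J_n^{-1},\qquad
J_n\al_n\asymp\mu_n\beta_n,\qquad D_n\beta_{n+1}\asymp\al_n .
\]
With $\al_{-1}=1$, one has $\Th_n^{-21}\al_{n-1}\le\beta_n\le\al_{n-1}$,
$J_n\al_n\lesssim\de_n^{25}\al_{n-1}$ and $\al_n\ge J_n^{-3}$.
\end{lemma}

\prova The coefficients in \eqref{eq:3.1} are non-negative. Hence the
closed cones of vectors having non-negative products with
$e_n,e_n',k_n$ are nested, and they contain a common $\om\ne0$. From
\eqref{eq:3.1}, $\al_n\ge\beta_{n+1}\ge\al_{n+1}$. If $\al_n=0$, then
$\om$ annihilates the basis of index $n+1$, which is impossible. It
follows that $\om\cdot m_n\asymp J_n\al_n$ and
$\om\cdot m_n'/\om\cdot m_n=\gamma+O(J_n^{-1})$. The Fibonacci matrix
fixes the slope $\gamma$ and contracts positive slopes, so we obtain the
first two relations. The third follows from the first one at level $n+1$.
The remaining bounds follow by induction, after normalising $\beta_0=1$.
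\EP

Set $L_n=\de_n\al_{n-1}/\al_n$, and measure the size of $\nu\in\ZZZ^3$ at
level $n$ by
\begin{equation}\label{eq:3.3}
|\nu|_n=\min\Big\{|l|+\sum_{j<n}\frac{|p_j|}{L_j}\;:\;
\nu=l+\sum_{j<n}p_jk_j,\ \ l\in\ZZZ^3,\ p_j\in\ZZZ\Big\}.
\end{equation}
This function is subadditive, and
$|\om\cdot\nu|\le|\nu|_{n+1}\le|\nu|_n\le|\nu|$.

\begin{lemma}\label{lem:3}
Let $n\ge0$ and $Y\ge1$.

(i) $\langle\nu\rangle_n\le\Th_n^{50}(|\nu|_n+|\om\cdot\nu|/\al_{n-1})$.

(ii) For any interval $I$, the number of $\nu$ with $|\nu|_n\le Y$ and
$\om\cdot\nu\in I$ is $\lesssim(\Th_n^{50}Y)^3(1+|I|/\al_{n-1})$.

(iii) If $\nu\notin\ZZZ k_n$ and $|\nu|_n\le Y\le J_n^{1/4}$, then
$|\om\cdot\nu|\ge\Th_n^{-72}\al_{n-1}/Y$.

(iv) $|rk_{n+1}|_{n+1}\ge\de_n^{-24}|r|$ for $r\in\ZZZ$.

(v) The vector $\om$ is Diophantine with exponent $24K$.
\end{lemma}

\prova (i) is trivial for $n=0$. Assume it for $n$, and write
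$\nu=\nu'+pk_n$ with $|\nu|_{n+1}=|\nu'|_n+|p|/L_n$. Applying (i) to
$\nu'$ we get
\begin{equation}\label{eq:3.4}
[\nu]_n\le\Th_n^{50}\big(|\nu|_{n+1}+|\om\cdot\nu|/\al_{n-1}\big).
\end{equation}
By \eqref{eq:3.1}, $\nu=vk_{n+1}+v'e_{n+1}+p'k_n$ with
$|v|+|v'|\lesssim[\nu]_n/\mu_n$. Taking the product with $\om$ gives
$|p'|\le|\om\cdot\nu|/\al_n+|v|+|v'|$. Since
$\langle\nu\rangle_{n+1}\lesssim D_n(|p'|+|v|+|v'|)$ and
$D_n/\mu_n\lesssim\de_n^{-45}$, we obtain (i) for $n+1$.

For (ii), divide $I$ into intervals of length at most $\al_{n-1}$ and
apply (i) to differences. In (iii) we may assume
$|\om\cdot\nu|\le\al_{n-1}$, so that
$\langle\nu\rangle_n\le Z:=2\Th_n^{50}Y\le J_n^{1/3}$. Then
$|\om\cdot\nu|/\beta_n\ge|a+a'\gamma|-CZ/J_n\ge c/Z$. Item (iv) follows
from \eqref{eq:3.4}, because $[rk_{n+1}]_n=|r|[m_n]_n$.

Given $\nu\ne0$, let $n$ be the first index with $|\nu|\le J_n^{1/4}$. By
(iii), $|\om\cdot\nu|\ge\al_n\ge J_n^{-3}$, whether or not
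$\nu\in\ZZZ k_n$. If $n\ge1$, then $J_n\le J_{n-1}^{2K}\le|\nu|^{8K}$.
This gives (v). \EP

Let $q_n$ be the third component of $k_n$, and let
$\pi_n\nu=\nu-\nu_3k_n/q_n$ be the projection along $k_n$ onto the plane
$\nu_3=0$. (The next proof shows that $q_n\neq0$.)

\begin{lemma}\label{lem:4}
(i) Any $\nu\in\ZZZ^3$ can be written as $\nu=l+\sum_{j\le n}p_jk_j$ with
\[
|p_n|\le|\nu_3/q_n|+1,\qquad|p_j|\lesssim J_j\quad(j<n),\qquad
|l|\lesssim|\pi_n\nu|+\Th_n^{50}.
\]
The digits are selected in the order $p_n,\dots,p_0$, and each can be
chosen freely between two consecutive integers.

(ii) For any real $\tau$ with $|\tau|\lesssim1$ there is $\nu$ such that
\[
|\om\cdot\nu-\tau|\le\de_n^{15}\al_n,\qquad|\pi_n\nu|\le\de_n^{-22},
\qquad|\nu_3/q_n|\lesssim\de_n^5\al_{n-1}/\al_n .
\]

(iii) There is $l_n^*\in\ZZZ^3$, with $|l_n^*|\lesssim\de_n^{-26}$, such
that $\nu=k_{n+1}-2l_n^*$ satisfies $|\nu|_{n+1}\lesssim1$,
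$|\pi_n\nu|\lesssim\Th_n^{50}$ and $|\nu_3/q_n|\lesssim J_n$.
\end{lemma}

\prova We claim that $|\pi_n\nu|$ and $|\nu_3/q_n|$ are at most
$\Th_n^{50}$ for $\nu=e_n,e_n'$. This is clear for $n=0$. If it holds for
$n$, the same quantities are $\lesssim\Th_n^{50}/\mu_n$ for $m_n$ and
$m_n'$. Since $k_{n+1}=m_n-J_nk_n$, we get
\[
|q_{n+1}|\asymp J_n|q_n|,\qquad
|k_{n+1}/q_{n+1}-k_n/q_n|=|\pi_nm_n|/|q_{n+1}|\le\de_n^{-26}/|q_{n+1}|.
\]
The claim for $n+1$ now follows from $e_{n+1}=m_n'-J_n'k_n$ and
$e_{n+1}'=k_n-D_ne_{n+1}$. Summing the last estimate shows that
$|k_n|\lesssim|q_n|$ and that, for $j<n$,
\begin{equation}\label{eq:3.5}
|\pi_j\nu|\lesssim\de_j^{-26},\quad|\nu_3|\lesssim|q_{j+1}|
\qquad\Longrightarrow\qquad|\pi_n\nu|\lesssim\de_j^{-26}.
\end{equation}

(i) Take for $p_j$ either of the two integers $\lfloor y\rfloor$,
$\lfloor y\rfloor+1$, where $yq_j$ is the third component of
$\nu-\sum_{i>j}p_ik_i$. Then $|l_3|\le1$, and \eqref{eq:3.5} applies to
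each $p_jk_j$ with $j<n$.

(iii) Apply (i) to $k_{n+1}$, and let $l_n^*$ be an integer point nearest
to $l/2$.

(ii) We use that the numbers $a+a'\gamma$, with $|a|+|a'|\lesssim Y$, are
$C/Y$-dense in $[-Y,Y]$. We reduce the error in successive steps. At a
level $j<n$ it is initially $\lesssim\al_{j-1}$. A combination of
$e_j,e_j'$ with coefficients $\lesssim1/\mu_j$ makes it
$\lesssim\mu_j\beta_j\asymp J_j\al_j$, and a multiple of $k_j$ makes it
at most $\al_j$. Both vectors satisfy \eqref{eq:3.5}. At level $n$ we use
coefficients $\lesssim\de_n^{-6}$, and then a multiple $pk_n$ with
$|p|\lesssim\de_n^6\al_{n-1}/\al_n$. This leaves an error
$\tau'\in[0,\al_n]$.

Finally choose integers $v',v$ with
$|v'-\tau'/\beta_{n+1}|\lesssim\de_n^{-4}$ and
$|v-v'/\gamma|\le\de_n^4$, and add $v'e_{n+1}+vk_{n+1}$. Here
$|v|+|v'|\lesssim D_n$, so the error becomes $\lesssim\de_n^{16}\al_n$.
The third component of this vector is
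$\lesssim D_nJ_n|q_n|\lesssim\de_n^5|q_n|\al_{n-1}/\al_n$. Modulo $k_n$ it
equals $v'm_n'+vm_n$, and $[v'm_n'+vm_n]_n\lesssim\de_n^{-21}$ by
\eqref{eq:3.2}. \EP

\section{Norms and normal form}\label{sec:4}

At level $n$ we use a weight, a cut-off and a threshold for the divisors:
\[
h_n=\Th_n^{-27},\qquad X_n=\Th_n^{28},\qquad\ka_n=\Th_n^{-300}\al_{n-1}.
\]
For $0<h\le1$ and a real \emph{centre} $\tau$, define
\begin{equation}\label{eq:4.1}
\|f\|_{n,h,\tau}=\sup_{\varrho\ge\al_{n-1}}\varrho^{-1/2}
\Big(\sum_{|\om\cdot\nu-\tau|\le\varrho}|\hat f_\nu|^2e^{2h|\nu|_n}\Big)^{1/2}.
\end{equation}
Moving the centre by $O(\al_{n-1})$ changes the norm by a bounded factor.
For a matrix $G$, let $\|G\|_{n,h,\rho,\tau}$ be the largest of the norms
of its entries, with centre $-\tau$ on the diagonal, $2\rho-\tau$ for
$G_{12}$, and $-2\rho-\tau$ for $G_{21}$. Directly from the definitions,
\begin{gather}
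\|e^{il\cdot\theta}G\|_{n,h,\rho,0}\le
e^{h|l|}\|G\|_{n,h,\rho,\om\cdot l},\label{eq:4.2}\\
\|e^{ipk_n\cdot\theta}f\|_{n+1,h,\tau}\le
(\al_{n-1}/\al_n)^{1/2}(1+|p|)^{1/2}e^{|p|/L_n}\|f\|_{n,h,\tau}.
\label{eq:4.3}
\end{gather}
If $|\tau|\lesssim1$, the Cauchy--Schwarz inequality and Lemma
\ref{lem:3}(ii), applied on dyadic ranges of $|\nu|_n$, give
\begin{equation}\label{eq:4.4}
\sup|f|\le\Th_n^{O(1)}\al_{n-1}^{-1/2}\|f\|_{n,h_n/2,\tau}.
\end{equation}

\begin{lemma}\label{lem:5}
Let $|\tau'|\lesssim1$. Suppose that each nonzero coefficient of $z$ has
$|\nu|_n\le X_n$ and $\hat z_\nu=\hat f_\nu/\Delta_\nu$, with
$|\Delta_\nu|\ge\max\{\ka_n,|\om\cdot\nu-\tau'|/2\}$. Then, for all $\tau$
and all $h\le h_n$,
\[
\sup|z|\le M,\qquad\|zF\|_{n,h,\tau+\tau'}\le M\|F\|_{n,h,\tau},
\qquad M=\Th_n^{O(1)}\al_{n-1}^{-1/2}\|f\|_{n,h_n,\tau'} .
\]
\end{lemma}

\prova Write $\al=\al_{n-1}$ and normalise the norms of $f$ and $F$ to
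$1$. All sequence norms below carry the weight $e^{h|\nu|_n}$, which is
submultiplicative. Split $z=\sum z_\varrho$ over $\varrho=2^j\al$,
according to $\varrho\le\max\{|\om\cdot\nu-\tau'|,\al\}<2\varrho$. There
are at most $\Th_n$ pieces. One has
$\|\hat z_\varrho\|_{\ell^2}\le\Th_n^{O(1)}\varrho^{-1/2}$, hence
$\|\hat z_\varrho\|_{\ell^1}\le\Th_n^{O(1)}\al^{-1/2}$ by Lemma
\ref{lem:3}(ii). This bounds $\sup|z|$.

We now estimate the $\ell^2$ norm of the modes of $z_\varrho F$ in the
window of radius $\varrho_0\ge\al$ around $\tau+\tau'$. If
$\varrho\le\varrho_0$, only the modes of $F$ within $3\varrho_0$ of
$\tau$ contribute, and Young's inequality gives
$\Th_n^{O(1)}(\varrho_0/\al)^{1/2}$. If $\varrho>\varrho_0$, only those
within $3\varrho$ of $\tau$ contribute. By Lemma \ref{lem:3}(ii), each of
them contributes to at most $\Th_n^{O(1)}\varrho_0/\al$ modes in the
window. Applying the Cauchy--Schwarz inequality to each coefficient of
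the product, we get the bound
\[
\|\hat z_\varrho\|_{\ell^2}\,(3\varrho)^{1/2}\,
(\Th_n^{O(1)}\varrho_0/\al)^{1/2}\le\Th_n^{O(1)}(\varrho_0/\al)^{1/2}.
\]
It remains to sum over $\varrho$. \EP

We call a real number $\rho$ \emph{non-resonant at level} $n$ if
\begin{equation}\label{eq:4.5}
|\om\cdot\nu-2\rho|\ge10\ka_n,\qquad|\om\cdot\nu-4\rho|\ge10\ka_n
\qquad\hbox{whenever }|\nu|_n\le3X_n .
\end{equation}
Set $d_\nu=(\om\cdot\nu-2\rho)^{-1}$ if $|\nu|_n\le X_n$, and $d_\nu=0$
otherwise. Let $T$ be the Fourier multiplier with symbol $d_\nu$, and
$Q_r(f)$ the coefficient of $\Re(f^*Tf)$ at the mode $rk_n$. For real
$\la$,
\begin{equation}\label{eq:4.6}
Q_r(f)=\frac12\sum_\nu\hat f_\nu\overline{\hat f_{\nu-rk_n}}
\,(d_\nu+d_{\nu-rk_n}).
\end{equation}

\begin{lemma}\label{lem:6}
Let $\rho$ and $G$ in \eqref{eq:2.1} be holomorphic on the disc
$|\la-\la_0|<\ka_n$, with $\la_0$ real. Suppose that $|\rho'-1|\le1/10$,
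that $\rho_0=\rho(\la_0)$ is non-resonant at level $n$ with
$|\rho_0|\lesssim1$, and that
$\|G\|_{n,h_n,\rho_0,0}\le\eps\al_{n-1}^{1/2}$ on the disc, with
$\eps\le\de_n^{0.9}$. Then there is $S$, holomorphic on the disc, which
conjugates \eqref{eq:2.1} to
\[
i\big(\rho_++w(k_n\cdot\theta)\big)\sigma+R,\qquad
w(x)=\sum_{r\ne0,\ |rk_n|_n\le X_n}\hat w_re^{irx},
\]
with the following properties.

(i) $\sup|S-1|\le\de_n^{0.8}$, and
$\|S^{-1}PS-P\|_{n,h_n,\rho_0,\tau}\le\de_n^{0.8}\|P\|_{n,h_n,\rho_0,\tau}$
for all matrix functions $P$ and all $\tau$.

(ii) $|\rho_+-\rho|\le\de_n^{0.8}\al_{n-1}$, and
$\|R\|_{n,h_n/2,\rho_0,0}$ is negligible.

(iii) $|Q_r(f)|\le\Th_n^{O(1)}\eps^2\al_{n-1}$ and
$|\hat w_r-\hat a_{rk_n}-Q_r(f)|\le\Th_n^{O(1)}\eps^3\al_{n-1}$ for the
indices $r$ occurring in $w$.

\noindent
The objects obtained on overlapping discs agree.
\end{lemma}

\prova Write $\al=\al_{n-1}$, and let $\Pi$ be the projection on the modes
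$|\nu|_n\le X_n$. We solve
\[
F=f+2iaz-f^*z^2,\qquad z=-iTF,
\]
in the ball $\|F\|_{n,h_n,2\rho_0}\le2\eps\al^{1/2}$. By \eqref{eq:4.5}
and Lemma \ref{lem:5}, multiplication by $z$ shifts centres by $2\rho_0$
and has norm at most $\Th_n^{O(1)}\eps$. So the equation is a contraction,
and $F-f$ has norm at most $\Th_n^{O(1)}\eps^2\al^{1/2}$. The solution is
the limit of iterates which are holomorphic in $\la$ and independent of
$\la_0$. In Lemma \ref{lem:1} we now have $E=(1-\Pi)F$, which is
negligible with the weight $h_n/2$.

Let $\phi=a-\Im(f^*z)$. With centre $0$, its norm is at most
$2\eps\al^{1/2}$, and the norm of $\phi-a-\Re(f^*Tf)$ is at most
$\Th_n^{O(1)}\eps^3\al^{1/2}$. Define $\rho_+-\rho+w(k_n\cdot\theta)$ as
the part of $\Pi\phi$ supported on $\ZZZ k_n$. Let $\Phi$ be the solution
of $\partial\Phi=\Pi\phi-(\rho_+-\rho+w)$ with zero average. By Lemma
\ref{lem:3}(iii), Lemma \ref{lem:5} applies to $\Phi$, with $\tau'=0$.

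Take $S=Ue^{i\Phi\sigma}$. Its entries are power series in $z,z^*,\Phi$,
which shift the centres by $2\rho_0,-2\rho_0,0$, respectively. This gives
(i). The remainder $R$ comes from $E$ and $(1-\Pi)\phi$, so it is
negligible. Finally $|rk_n|_n\ge|r|$ by Lemma \ref{lem:3}(iv). Hence the
modes of $w$ satisfy $|r|\le X_n$ and $|r|\al_n\le\al$. The coefficient of
a function at such a mode, or at $0$, is at most $\al^{1/2}$ times its
norm with centre $0$. This gives the remaining bounds. \EP

\section{The iterative construction}\label{sec:5}

We construct real trigonometric polynomials $V_n$ and decreasing
measurable sets $\Lambda_n\subset[a,b]$, together with functions
$B_n,\rho_n,w_n,R_n$ holomorphic in
$\{\la:{\rm dist}(\la,\Lambda_n)<\ka_n\}$. We denote by $\Psi_n(x)$ the
primitive of $w_n(x)/\al_n$ with zero average. On $\TTT^3$, both $w_n$
and $\Psi_n$ are evaluated at $x=k_n\cdot\theta$, so that
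$\partial\Psi_n=w_n$. We start from $\Lambda_{-1}=[a,b]$, $\rho_{-1}=\la$,
$B_{-1}=1$ and $\Psi_{-1}=0$. The requirements at level $n$ are as
follows.

\smallskip
(H1) For $\la\in\Lambda_n$, $\rho_{n-1}(\la)$ is non-resonant at level $n$.

(H2) $B_n=B_{n-1}e^{i\Psi_{n-1}\sigma}S_n$ conjugates $F[V_n]$ to
$i(\rho_n+w_n)\sigma+R_n$. Here $S_n,\rho_n,w_n,R_n$ are given by Lemma
\ref{lem:6}, with $\rho=\rho_{n-1}$, around each point of $\Lambda_n$.

(H3) $\sum_r|r|^4|\hat w_{n,r}|\le\de_n^{1.9}\al_{n-1}$ on the whole
domain. On $\Lambda_n$,
\begin{equation}\label{eq:5.1}
s_n:=2|\hat w_{n,1}|\ge\de_n^{2.1}\al_{n-1},\qquad
\sum_{|r|\ge2}|r|^4|\hat w_{n,r}|\le\de_n^{1/2}s_n .
\end{equation}

So $w_n$ is close to a translate of $s_n\cos x$, and
$\al_n\ll s_n\ll\ka_n$. By Cauchy's estimates,
\begin{equation}\label{eq:5.2}
|\rho_n'-1|\le1/10,\qquad\sum_r|r|^4|\partial_\la\hat w_{n,r}|\le\de_n
\qquad\hbox{for }{\rm dist}(\la,\Lambda_n)\le\ka_n/2 .
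\end{equation}
Until Lemma \ref{lem:12} we assume (H1)--(H3) at the levels $0,\dots,n$.

A further perturbation $W$ of the potential appears in the new variables
as $WN_n$ or, once $w_n$ has been removed, as $WN_n^+$, where
\[
N_n=\chi B_n^{-1}NB_n,\qquad N_n^+=e^{-i\Psi_n\sigma}N_ne^{i\Psi_n\sigma},
\qquad N_{-1}^+=\chi N .
\]
For $\la\in\Lambda_n$ and $\tau\in\RRR$ we set
\begin{align*}
\NN_n(\tau,\la)&=\sup_{|\la'-\la|<\ka_n}
\|N_n(\la')\|_{n,h_n,\rho_n(\la),\tau},\\
\NN_n^+(\tau,\la)&=\sup_{|\la'-\la|<\al_n}
\|N_n^+(\la')\|_{n+1,h_n/2,\rho_n(\la),\tau}.
\end{align*}
Both are even in $\tau$, because $(N_n)_{21}=(N_n)_{12}^*$ and
$(N_n)_{22}=(N_n)_{11}^*$. Lemma \ref{lem:6} gives
\begin{equation}\label{eq:5.3}
\NN_0\lesssim1,\qquad\NN_n\lesssim\NN_{n-1}^+\quad(n\ge1).
\end{equation}

\subsection{Sidebands}

Passing from $N_n$ to $N_n^+$ leaves the diagonal unchanged and
multiplies the entry $(1,2)$ by
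\[
e^{-2i\Psi_n(x)}=\sum_pg_{n,p}e^{ipx}.
\]
For real $\la$ let $w_n^\pm$ be the maximum and the minimum of $w_n$, and
set $\Omega_n=2s_n/\al_n$.

\begin{lemma}\label{lem:7}
Let $\la\in\Lambda_n$. Evaluate $s_n,w_n^\pm$ at $\la$, and $g_{n,p}$ at
any $\la'$ with $|\la'-\la|<\al_n$.

(i) $\sum_p|g_{n,p}|^2\lesssim1$, and
$|g_{n,p}|\lesssim\Omega_n^{-1/2}(1+s_n/y)$, where
$y=\min_\pm|p\al_n+2w_n^\pm|$.

(ii) $|g_{n,p}|\lesssim e^{-|p|/(2X_n)}$ for $|p|\ge L_n$.

(iii) If $\la'=\la$ and $|p|\le\Omega_n/2$, then
$\max\{|g_{n,p}|,|g_{n,p+1}|\}\ge c_0\Omega_n^{-1/2}$, for an absolute
constant $c_0>0$.
\end{lemma}

\prova By \eqref{eq:5.2}, $e^{-2i(\Psi_n(\la')-\Psi_n(\la))}$ is bounded
in $C^1$. This gives the first bound in (i). It also shows that $g_{n,p}$
is an oscillatory integral with bounded amplitude and real phase
$\psi=-2\Psi_n(\la,x)-px$, with $\psi'=-(2w_n+p\al_n)/\al_n$. Put
$\bar y=\min\{1,y/s_n\}$. By \eqref{eq:5.1}, $w_n$ has exactly two
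critical points, both non-degenerate. Within distance $c\sqrt{\bar y}$ of
them, $|\psi'|\gtrsim\Omega_n\bar y$ and $\psi'$ is monotone on each side.
Elsewhere $|\psi''|\gtrsim\Omega_n\sqrt{\bar y}$. Van der Corput's lemma
\cite[Ch.~VIII]{St} gives
$|g_{n,p}|\lesssim(\Omega_n\bar y)^{-1}+\Omega_n^{-1/2}\bar y^{-1/4}$,
which implies (i).

The degree of $w_n$ is at most $X_n$. So (H3) gives
$|2\Im\Psi_n|\le C+L_n/(2X_n)$ for $|\Im x|\le1/X_n$, the imaginary part
being the ordinary one. Shifting the contour gives (ii).

In (iii) the phase has two uniformly non-degenerate stationary points
$x_1,x_2$, with $|e^{ix_1}-e^{ix_2}|\ge1$. For $r=0,1$ regard $e^{-irx}$
as an amplitude. The stationary phase formula gives
\[
g_{n,p+r}=\Omega_n^{-1/2}\big(A_1e^{-irx_1}+A_2e^{-irx_2}\big)
+O(\Omega_n^{-1}),\qquad|A_1|\asymp|A_2|\asymp1 .
\]
The bracket cannot be small for both values of $r$. \EP

\subsection{Upper bounds}

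We call $\tau$ \emph{admissible} if $|\om\cdot\nu+\tau|\ge\ka_j$ for all
$j\le n$ and all $\nu$ with $|\nu|_j\le X_j$. This condition is symmetric
in $\tau$ and does not involve $\la$. For real $\la$ let $y_j(\tau,\la)$
be the smallest of the numbers
\begin{equation}\label{eq:5.4}
|\om\cdot\nu+\tau-2\rho_j-2w_j^\pm|,\qquad
|\om\cdot\nu+\tau+2\rho_j+2w_j^\pm|,\qquad|\nu|_j\le X_j,
\end{equation}
and set $\xi_j=1+\al_{j-1}/\max\{y_j,\al_j\}$.

\begin{lemma}\label{lem:8}
If $\tau$ is admissible, $j\le n$ and $\la\in\Lambda_j$, then
$\NN_j^+\le\de_j^{-2}\xi_j\NN_j$.
\end{lemma}

\prova We drop the index $j$, except in $\al_j$ and $\al_{j-1}$, and
normalise $\NN_j=1$. We must bound by $\de^{-2}\xi\sqrt\varrho$ the
weighted $\ell^2$ norm of the modes of each entry of $N_j^+$ in the window
of radius $\varrho\ge\al_j$ around its centre.

For a diagonal entry this is immediate if $\varrho\ge\al_{j-1}$. If
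$\varrho<\al_{j-1}$, the modes with $|\nu|_j>X$ are negligible, since the
weight has been halved. By admissibility the other modes enter the window
only when $\varrho\ge\ka$. Their norm is then at most
$\al_{j-1}^{1/2}\le\Th^{150}\sqrt\varrho$.

Let now $F=(N_j)_{12}$; the entry $(2,1)$ is treated symmetrically. By
\eqref{eq:4.3} and Lemma \ref{lem:7}(ii), the sidebands with $|p|>L$ are
negligible. For an interval $I$ of length $\al_{j-1}$, let $F_I$ be the
$\ell^2$ norm, with weight $e^{h|\nu|_j}$, of the modes of $F$ with
$\om\cdot\nu\in I$. By Lemma \ref{lem:3}(ii),
\begin{equation}\label{eq:5.5}
\sum_{\om\cdot\nu\in I}|\hat F_\nu|e^{h|\nu|_j/2}\le\Th^{O(1)}F_I ,
\end{equation}
and the terms with $|\nu|_j>X$ are negligible compared with $F_I$. Each
mode $\nu$ generates the modes $\nu+pk_j$, $|p|\le L$, with coefficients
$\hat F_\nu g_p$. Their frequencies are within $\al_{j-1}$ of
$\om\cdot\nu$, and $|\nu+pk_j|_{j+1}\le|\nu|_j+1$. Since
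$\sum|g_p|^2\lesssim1$, summing \eqref{eq:5.5} in $\ell^2$ over $I$ gives
the bound $\Th^{O(1)}\sqrt\varrho$ for $\varrho\ge\al_{j-1}$.

For $\al_j\le\varrho<\al_{j-1}$ only boundedly many intervals contribute,
and they have $F_I\lesssim\al_{j-1}^{1/2}$. Fix $\nu$ with $|\nu|_j\le X$,
and consider the sum $\Sigma$ of $|g_p|^2$ over those $p$ for which
$|\om\cdot\nu+p\al_j+\tau-2\rho|\le\varrho$. If $\varrho\le y_j/2$, there
are $\lesssim\varrho/\al_j$ terms, and each satisfies
$|p\al_j+2w^\pm|\ge y_j/2$. So Lemma \ref{lem:7}(i) gives
$\Sigma\lesssim(\varrho/s)(1+s/y_j)^2$. Otherwise
$\Sigma\lesssim1\lesssim\varrho/\max\{y_j,\al_j\}$. In both cases
$\Sigma\lesssim\de^{-2.1}\xi^2\varrho/\al_{j-1}$, and we conclude by
\eqref{eq:5.5}. \EP

\begin{lemma}\label{lem:9}
If $\tau$ is admissible, then
$\int_{\Lambda_n}\NN_n^+(\tau,\la)^{1/2}\,d\la\le\de_n^{-2}$.
\end{lemma}

\prova Let $U_j$ be the union of the dyadic intervals which meet
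$\Lambda_j$ and have length in $(\ka_j/8,\ka_j/4]$. These sets decrease
with $j$. Let $I$ be one of the intervals of $U_j$. By \eqref{eq:5.2},
the functions inside the moduli in \eqref{eq:5.4} are monotone on $I$,
with slopes of modulus between $1$ and $3$. By Lemma \ref{lem:3}(ii), at
most $\Th_j^{O(1)}$ of them take values of modulus less than $\al_{j-1}$
on $I$. Hence
\[
\int_I\xi_j^{1/2}\,d\la\le\Th_j^{O(1)}(\al_{j-1}|I|)^{1/2}\le\Th_j^{O(1)}|I| .
\]
For $i<j$ one has $|I|\le\al_i$, so $\xi_i$ varies on $I$ by a bounded
factor. Since $C^j\le\Th_j$,
\[
\int_{U_j}\prod_{i\le j}\xi_i^{1/2}\,d\la\le
\Th_j^{O(1)}\int_{U_{j-1}}\prod_{i<j}\xi_i^{1/2}\,d\la ,
\]
with the last integral replaced by a constant when $j=0$. By iteration
the left-hand side for $j=n$ is at most $\Th_n^{O(1)}$. By Lemma
\ref{lem:8} and \eqref{eq:5.3},
$\NN_n^+\le C^{n+1}\prod_{j\le n}\de_j^{-2}\xi_j$, and the assertion
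follows. \EP

\subsection{Lower bounds}

Let $\la\in\Lambda_n$, and write $b=(N_n^+)_{12}$. We call
$\nu=\sum_{j\le n}p_jk_j$ a \emph{chain} for $\la$ if
\begin{equation}\label{eq:5.6}
|p_j|\al_j\le\de_j^4\al_{j-1},\qquad|g_{j,p_j}|\ge c_0\Omega_j^{-1/2}
\qquad(0\le j\le n).
\end{equation}
A chain satisfies $|\nu|_{n+1}\le1$. The next lemma shows that its
coefficient in $b$ is governed by the product of the corresponding
sidebands.

\begin{lemma}\label{lem:10}
Let $\nu$ be a chain for $\la$, and suppose that
$|\tau+\om\cdot\nu-2\rho_n|\le\al_n$. Then $\tau$ is admissible,
$\NN_n^+(\tau,\la)\le\de_n^{-6}$, and $|\hat b_\nu|\ge\al_n^{1/2}$.
\end{lemma}

\prova Let $\nu_j=\sum_{i<j}p_ik_i$, so that $|\nu_j|_j\le1$. Since
$|\rho_n-\rho_j|\le\al_j$, we have
\begin{equation}\label{eq:5.7}
|\tau+\om\cdot\nu_j-2\rho_j|\le3\de_j^4\al_{j-1}\qquad(j\le n).
\end{equation}
Take $|\nu'|_j\le X_j$. Up to an error $O(\de_j^4\al_{j-1})$, the number
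$\om\cdot\nu'+\tau$ equals $\om\cdot(\nu'-\nu_j)+2\rho_j$. By (H1) its
modulus is at least $\ka_j$, so $\tau$ is admissible. The condition on
$4\rho$ in \eqref{eq:4.5} shows in the same way that the second number in
\eqref{eq:5.4} is at least $\ka_j$. So is the first one if
$\nu'-\nu_j\notin\ZZZ k_j$, by Lemma \ref{lem:3}(iii). If
$\nu'-\nu_j\in\ZZZ k_j$, then $|\om\cdot(\nu'-\nu_j)|\le2X_j\al_j$, and the
first number is at least $s_j$. Thus $\xi_j\lesssim\de_j^{-2.1}$. Lemma
\ref{lem:8} and \eqref{eq:5.3} give $\NN_j^+\le\de_j^{-6}$ for all
$j\le n$.

Let $b_j$ be the coefficient of $(N_{j-1}^+)_{12}$ at $\nu_j$. Then
$|b_0|=|\chi|/2$ and $b_{n+1}=\hat b_\nu$. Let $A_r$ be the coefficient of
$(N_j)_{12}$ at $\nu_j+rk_j$, so that
\[
b_{j+1}=\sum_rA_r\,g_{j,p_j-r}.
\]
By \eqref{eq:5.7}, the mode $\nu_j+rk_j$ is within $(1+|r|)\al_{j-1}$ of
the centre $2\rho_j-\tau$. We use $N_j=S_j^{-1}N_{j-1}^+S_j$. By Lemma
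\ref{lem:6}(i), and since $|\nu_j+rk_j|_j\ge|r|-1$, the coefficient of
$(N_j-N_{j-1}^+)_{12}$ at this mode is at most
\[
\de_j^{0.8}\Th_j^{O(1)}\al_{j-1}^{1/2}(1+|r|)^{1/2}e^{-h_j|r|}.
\]
For $r\ne0$ the coefficient of $(N_{j-1}^+)_{12}$ satisfies the same
bound. Indeed it vanishes if $j=0$. If $j\ge1$, it carries a factor
$\exp(-ch_{j-1}\de_{j-1}^{-24}|r|)$, by Lemma \ref{lem:3}(iv). Hence
\[
|A_0-b_j|+\sum_{r\ne0}|A_r|\le\de_j^{1/2}\al_{j-1}^{1/2},
\]
and the terms with $|r|>\Omega_j/4$ are negligible. For the other terms
$|p_j-r|\le\Omega_j/2$, so $|g_{j,p_j-r}|\lesssim\Omega_j^{-1/2}$ by Lemma
\ref{lem:7}(i). If $|b_j|\gtrsim\al_{j-1}^{1/2}$, we conclude that
\[
|b_{j+1}|\gtrsim\al_{j-1}^{1/2}\Omega_j^{-1/2}\gtrsim\de_j^{-0.9}\al_j^{1/2}.
\]
In particular $|b_{j+1}|\ge\al_j^{1/2}$, and the lemma follows by
induction on $j$. \EP

\subsection{The next resonance}

Write $k=k_{n+1}$ and $l^*=l_n^*$. The next perturbation will be supported
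on
\[
\LL=\LL_+\cup\LL_-,\qquad
\LL_\pm=\{l\in\ZZZ^3:|l\mp l^*|\le\de_n^{-23},\
\om\cdot l\hbox{ is admissible}\}.
\]
The sets $\LL_+$ and $\LL_-=-\LL_+$ are disjoint, by Lemmata
\ref{lem:3}(iv) and \ref{lem:4}(iii). Moreover $\#\LL\le\de_n^{-70}$, and
$|l|\le\de_n^{-27}=h_{n+1}^{-1}$ on $\LL$.

Let $\la\in\Lambda_n$ be such that $\rho_n(\la)$ is non-resonant at level
$n+1$. Define $d_\nu$ and $Q_r$ at level $n+1$, with $\rho=\rho_n$. For
$W=\sum_l\hat W_le^{il\cdot\theta}$, \eqref{eq:4.6} reads
$Q_r(Wb)=\sum_{l,l'}\hat W_l\overline{\hat W_{l'}}H_r(l,l')$, where
\begin{equation}\label{eq:5.8}
H_r(l,l')=\frac12\sum_\nu\hat b_{\nu-l}\,\overline{\hat b_{\nu-rk-l'}}\,
(d_\nu+d_{\nu-rk}).
\end{equation}

\begin{lemma}\label{lem:11}
There are $l\in\LL_+$ and $l'\in\LL_-$ such that
$|H_1(l,l')|\ge\de_n^{-14}$ and $|H_1(-l',-l)|\le\de_n^{-13}$.
\end{lemma}

\prova By Lemma \ref{lem:4}(iii), $|\om\cdot l^*|\lesssim1$. Let $\nu^0$
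be given by Lemma \ref{lem:4}(ii) with $\tau=2\rho_n-\om\cdot l^*$, and
set $\nu^*=l^*+\nu^0$. Thus
\[
|\om\cdot\nu^*-2\rho_n|\le\de_n^{15}\al_n .
\]
Apply Lemma \ref{lem:4}(i) to $\nu^0$ and to $\nu^0-(k-2l^*)$. The digits
satisfy the first condition in \eqref{eq:5.6}. By Lemma \ref{lem:7}(iii)
they can be chosen so as to satisfy the second one too. We obtain chains
$\nu^1,\nu^2$ with
\[
\nu^*=l+\nu^1,\qquad\nu^*-k=l'+\nu^2,\qquad
|l-l^*|,\ |l'+l^*|\le\de_n^{-23}.
\]
Lemma \ref{lem:10} applies with $\tau=\om\cdot l$ and with
$\tau=\om\cdot l'$. So $l\in\LL_+$, $l'\in\LL_-$, and
$\NN_n^+\le\de_n^{-6}$ at $\pm\om\cdot l$ and $\pm\om\cdot l'$. The modes
$\nu^*$ and $\nu^*-k$ lie within the cut-off $X_{n+1}$. Since
$\al_{n+1}<\ka_{n+1}$, their divisors have the same sign. Therefore the
term $\nu=\nu^*$ of $H_1(l,l')$ has modulus at least $\de_n^{-15}/2$.

Consider now all the other terms of $H_1(l,l')$, and all the terms of
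$H_1(-l',-l)$. Put $\Delta=|\om\cdot\nu-2\rho_n|$. By the Cauchy--Schwarz
inequality, each dyadic range of $\Delta\ge\al_n/2$ contributes
$O(\de_n^{-12})$, and there are at most $\Th_n$ such ranges. Among the
terms with $\Delta<\al_n/2$, those in which the first factor $\hat b$ has
an index $\nu'$ with $|\nu'|_{n+1}>X_n$ are negligible. We show that there
are no others.

Note that if $|\nu''|_{n+1}\le X_n+1$, then $\nu''=\bar\nu+pk_n$ with
$|\bar\nu|_n\le X_n+1$ and $|p|\al_n\le\ka_n$. In $H_1(l,l')$ take
$\nu''=\nu-\nu^*=\nu'-\nu^1$. Then $|\om\cdot\nu''|<\al_n$, so
$\bar\nu\in\ZZZ k_n$ by Lemma \ref{lem:3}(iii). This forces $\nu''=0$. In
$H_1(-l',-l)$ take $\nu''=\nu'+\nu^2=\nu+\nu^*-k$. Then
$|\om\cdot\nu''-4\rho_n|<\al_n$, so
$|\om\cdot\bar\nu-4\rho_{n-1}|<10\ka_n$, which contradicts (H1). \EP

\begin{lemma}\label{lem:12}
The conditions (H1)--(H3) can be met at all levels, with
$V_0=\de_0^2\cos\theta_3$,
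\[
V_{n+1}-V_n=\de_{n+1}\al_n^{1/2}\sum_{l\in\LL}\zeta_le^{il\cdot\theta},
\qquad|\zeta_l|\le1,\quad\zeta_{-l}=\bar\zeta_l,
\]
and $\meas(\Lambda_{n-1}\setminus\Lambda_n)\lesssim\Th_n^{-1/2}$ for all
$n\ge0$.
\end{lemma}

\prova First consider (H1) at a level $j\ge0$. Cover $\Lambda_{j-1}$ by
$O(1/\al_{j-1})$ intervals of length $\al_{j-1}$, on which
$|\rho_{j-1}'-1|\le1/10$. By Lemma \ref{lem:3}(ii), \eqref{eq:4.5} fails
on a subset of measure $\lesssim\Th_j^{234}\ka_j$ of each of them. So (H1)
removes a set of measure $\lesssim\Th_j^{-1}$.

At level $0$ this defines $\Lambda_0$. Lemma \ref{lem:6} applies to
$G=\chi V_0N$, with $\eps=C\de_0^2$ and $a=-\chi V_0/2$. Its part (iii)
gives (H3).

Assume that levels $0,\dots,n$ have been constructed. Let
$\Lambda'\subset\Lambda_n$ be the set where (H1) holds at level $n+1$ and
$\NN_n^+(\om\cdot l,\la)\le\de_n^{-150}$ for all $l\in\LL$. By Lemma
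\ref{lem:9} and Markov's inequality,
$\meas(\Lambda_n\setminus\Lambda')\lesssim\de_n$. This set does not depend
on the $\zeta_l$.

Put $W=V_{n+1}-V_n$. The matrix $B_ne^{i\Psi_n\sigma}$ conjugates
$F[V_{n+1}]$ to
\[
i\rho_n\sigma+G,\qquad G=WN_n^++e^{-i\Psi_n\sigma}R_ne^{i\Psi_n\sigma}.
\]
The last term is negligible in the norm of level $n+1$, by \eqref{eq:4.3}
and Lemma \ref{lem:7}. By \eqref{eq:4.2}, Lemma \ref{lem:6} applies at
level $n+1$ around each point of $\Lambda'$, with
$\eps=\Th_{n+1}^{221}\de_{n+1}$. This gives (H2).

We examine the terms in Lemma \ref{lem:6}(iii). For $l,l'\in\LL$, Lemmata
\ref{lem:3}(iv) and \ref{lem:4}(iii) give
\[
|rk-l|_{n+1}\ge\de_n^{-23}\quad(r\in\ZZZ),\qquad
|rk+l'-l|_{n+1}\ge\de_n^{-23}\quad(|r|\ge2).
\]
Indeed, up to vectors of size $O(\de_n^{-23})$, $2(rk-l)$ is an odd
multiple of $k$, and $rk+l'-l$ is one of $rk$, $(r\pm1)k$. The norm of
$N_n^+$ has the weight $h_n/2$. So the first bound makes $\hat a_{rk}$
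negligible. In \eqref{eq:5.8} the indices of the two factors $\hat b$
differ by $rk+l'-l$. So the second bound, with the Cauchy--Schwarz
inequality on dyadic ranges of the divisor, makes $H_r(l,l')$ negligible
for $|r|\ge2$. We obtain the first bound in (H3) and, for
$\la\in\Lambda'$,
\begin{gather*}
|\hat w_{n+1,r}|\le\Th_{n+1}^{O(1)}\de_{n+1}^3\al_n\qquad(|r|\ge2),\\
|\hat w_{n+1,1}-\de_{n+1}^2\al_nP_\la(\zeta)|\le
\Th_{n+1}^{O(1)}\de_{n+1}^3\al_n,\qquad
P_\la(\zeta)=\sum_{l,l'\in\LL}\zeta_l\bar\zeta_{l'}H_1(l,l').
\end{gather*}
Thus \eqref{eq:5.1} holds at level $n+1$ whenever
$|P_\la(\zeta)|\ge\de_n$.

Choose the $\zeta_l$, $l\in\LL_+$, independently and uniformly in the unit
disc. For $\la\in\Lambda'$ take $l,l'$ from Lemma \ref{lem:11}. The
coefficient of $\zeta_l\zeta_{-l'}$ in $P_\la$ is
$H_1(l,l')+H_1(-l',-l)$, or $H_1(l,l')$ if $l=-l'$. Its modulus is at
least $1$. Fix all the other variables. Then the real or the imaginary
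part of $P_\la$ is a quadratic polynomial in at most four real variables,
with supremum at least $c$ on a fixed convex body. For such a polynomial
the set where the modulus is less than $y$ has measure
$\lesssim y^{1/2}$, by the Remez inequality in several variables
\cite{BG}. So $|P_\la|<\de_n$ with probability $\lesssim\de_n^{1/2}$. By
Fubini's theorem there is a choice of $\zeta$ for which this happens on a
set of $\la$ of measure $\lesssim\de_n^{1/2}$. Removing that set from
$\Lambda'$ we obtain $\Lambda_{n+1}$. \EP

\section{Non-reducibility on a large measure set}\label{sec:6}

Let $\Lambda=\bigcap_n\Lambda_n$. By Lemma \ref{lem:12},
$\meas([a,b]\setminus\Lambda)\lesssim\Th_0^{-1/2}$. For every $j\ge0$,
\[
\|V_{n+1}-V_n\|_{C^j}\le C_j\,\de_n^{-70-27j}J_n^{-1/2}
\le C_j\,\de_n^{2^{n-1}K_1-70-27j}.
\]
Hence $V_n$ converges in $C^\infty$ to a function $V$. By the choice of
$K_1$, both $\|V\|_{C^m}$ and $\meas([a,b]\setminus\Lambda)$ are less than
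$\eta$ if $\de_0$ is small. From now on $\la\in\Lambda$ is fixed.

\begin{lemma}\label{lem:13}
There are a continuous map $B:\TTT^3\to{\rm SU}(1,1)$ and a real number
$\rho$ such that the solutions of $\dot x=F[V](\theta+\om t)x$ are
\begin{equation}\label{eq:6.1}
x(t)=B(\theta+\om t)e^{i\Gamma_t(\theta)\sigma}x_0,\qquad
\Gamma_t(\theta)=\rho t+\sum_{j\ge0}\int_0^tw_j(k_j\cdot\theta+\al_jt')\,dt',
\end{equation}
with $x_0$ constant.
\end{lemma}

\prova Let $\Xi_n=\sum_{j<n}\Psi_j$ and $\tilde B_n=B_ne^{-i\Xi_n\sigma}$.
By (H2),
$\tilde B_{n+1}=\tilde B_ne^{i\Xi_{n+1}\sigma}S_{n+1}e^{-i\Xi_{n+1}\sigma}$.
Since $\Xi_{n+1}$ is real, Lemma \ref{lem:6}(i) shows that $\tilde B_n$
converges uniformly to some $B$. Moreover $\tilde B_n$ conjugates $F[V_n]$
to
\[
i\Big(\rho_n+\sum_{j\le n}w_j\Big)\sigma+e^{i\Xi_n\sigma}R_ne^{-i\Xi_n\sigma}.
\]
Here $\rho_n$ converges, $\sum_jw_j$ converges uniformly, and
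$\sup|R_n|\to0$ by \eqref{eq:4.4}. We pass to the limit in the
fundamental solutions, for $t$ in bounded intervals. \EP

In particular all solutions are bounded, and the Lyapunov exponent is
zero.

\begin{lemma}\label{lem:14}
For all $\theta\in\TTT^3$, $\ka\in\RRR$ and continuous $g$,
\begin{equation}\label{eq:6.2}
\lim_{T\to\infty}\frac1T\int_0^Te^{i(\Gamma_t(\theta)-\ka t)}
g(\theta+\om t)\,dt=0 .
\end{equation}
\end{lemma}

\prova Suppose not. The averages in \eqref{eq:6.2} are complex measures
acting on $g$, and along some sequence they converge weakly to a nonzero
measure. By unique ergodicity the limit has a bounded density $u$.
Shifting the interval of integration by $t$ shows that
\[
u(\theta+\om t)=e^{i(\Gamma_t(\theta)-\ka t)}u(\theta)
\qquad\hbox{for almost every }\theta .
\]
By ergodicity $|u|$ is constant. Translations are continuous in $L^2$, so
the mean of $e^{i\Gamma_{t_n}}$ over $\TTT^3$ has modulus tending to $1$
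whenever $t_n\om\to0$ in $\TTT^3$. We construct a sequence for which it
tends to $0$.

Write $J=J_{n-1}$, with $n$ large. By Dirichlet's theorem there is an
integer $1\le q\le J^{20}$ such that $q\om$ is within $CJ^{-10}$ of
$\ZZZ^3$. Set $t_n=2\pi qJ^5$. Then $t_n\om$ is within $CJ^{-5}$ of
$2\pi\ZZZ^3$, and $J^5\le t_n\lesssim J^{25}$.

The terms $j<n$ of $\Gamma_{t_n}$ add up to
$\Xi_n(\theta+\om t_n)-\Xi_n(\theta)$. This tends to zero, because
$|\nabla\Xi_n|\lesssim\sum_{j<n}|k_j|/\al_j\lesssim J^4$. The terms $j>n$
are $O(t_n\al_n)$, and the term $j=n$ equals
$t_nw_n(k_n\cdot\theta)+O(t_n^2\al_n)$. Since $\al_n\le J^{-K}$,
\[
\Gamma_{t_n}(\theta)=\rho t_n+t_nw_n(k_n\cdot\theta)+o(1)
\]
uniformly in $\theta$. Finally $t_ns_n\ge J^2\de_n^{2.1}\to\infty$. By
\eqref{eq:5.1} and van der Corput's lemma, the mean of $e^{it_nw_n}$ is
$O((t_ns_n)^{-1/2})$, which tends to zero. \EP

We can now complete the proof of Theorem \ref{thm:1}. Formula
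\eqref{eq:1.3} follows from \eqref{eq:6.1}, \eqref{eq:6.2} and its complex
conjugate.

Suppose that the system were reducible by a measurable map, defined on the
torus or on a finite cover. An eigenvector of the constant matrix would
give solutions $e^{zt}v(\theta+\om t)$, with $v$ measurable and nonzero.
By \eqref{eq:6.1}, a nonzero component $u$ of $B^{-1}v$ satisfies
\[
e^{\pm i\Gamma_t(\theta)}u(\theta)=e^{zt}u(\theta+\om t).
\]
The base flow preserves a finite measure and is ergodic, so $z$ is
imaginary and $|u|$ is constant. Some Fourier coefficient of $u$ is
nonzero. By the ergodic theorem, for almost every $\theta$ the function
$t\mapsto e^{\pm i\Gamma_t(\theta)}$ then has a nonzero mean against some
$e^{-i\ka t}$. This contradicts \eqref{eq:6.2} with $g=1$.

If $d>3$, regard $V$ as a function on $\TTT^d$ and replace $\om$ by
$(\om,\om')$, with $\om'\in\RRR^{d-3}$. By the Borel--Cantelli lemma, for
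almost every $\om'$ this vector is Diophantine with exponent
$\max\{24K,d+1\}$. The solutions do not change, and the argument of the
preceding paragraph applies on $\TTT^d$ as well. \EP

\begin{thebibliography}{99}

\bibitem{AnK}
D.V. Anosov, A.B. Katok,
\textit{New examples in smooth ergodic theory. Ergodic diffeomorphisms},
Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{A}
A. Avila,
\textit{On the Kotani--Last and Schr\"odinger conjectures},
J. Amer. Math. Soc. \textbf{28} (2015), 579--616.

\bibitem{AFK}
A. Avila, B. Fayad, R. Krikorian,
\textit{A KAM scheme for ${\rm SL}(2,\RRR)$ cocycles with Liouvillean
frequencies},
Geom. Funct. Anal. \textbf{21} (2011), 1001--1019.

\bibitem{AK}
A. Avila, R. Krikorian,
\textit{Reducibility or nonuniform hyperbolicity for quasiperiodic
Schr\"odinger cocycles},
Ann. of Math. \textbf{164} (2006), 911--940.

\bibitem{B}
J. Bourgain,
\textit{On the spectrum of lattice Schr\"odinger operators with
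deterministic potential II},
J. Anal. Math. \textbf{88} (2002), 221--254.

\bibitem{BG}
Yu.A. Brudnyi, M.I. Ganzburg,
\textit{On an extremal problem for polynomials in $n$ variables},
Math. USSR-Izv. \textbf{7} (1973), 345--356.

\bibitem{CG}
A. Cai, L. Ge,
\textit{Reducibility of finitely differentiable quasi-periodic cocycles
and its spectral applications},
arXiv:1712.09041.

\bibitem{DS}
E.I. Dinaburg, Ya.G. Sinai,
\textit{The one-dimensional Schr\"odinger equation with a quasiperiodic
potential},
Funct. Anal. Appl. \textbf{9} (1975), 279--289.

\bibitem{E}
L.H. Eliasson,
\textit{Floquet solutions for the $1$-dimensional quasi-periodic
Schr\"odinger equation},
Comm. Math. Phys. \textbf{146} (1992), 447--482.

\bibitem{FK}
B. Fayad, R. Krikorian,
\textit{Rigidity results for quasiperiodic ${\rm SL}(2,\RRR)$-cocycles},
J. Mod. Dyn. \textbf{3} (2009), 479--510.

\bibitem{G}
G. Gentile,
\textit{Resummation of perturbation series and reducibility for Bryuno
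skew-product flows},
arXiv:math/0512026.

\bibitem{HWZ}
X. Hou, J. Wang, Q. Zhou,
\textit{Absolutely continuous spectrum of multifrequency quasiperiodic
Schr\"odinger operator},
arXiv:2004.04409.

\bibitem{HY}
X. Hou, J. You,
\textit{Almost reducibility and non-perturbative reducibility of
quasi-periodic linear systems},
Invent. Math. \textbf{190} (2012), 209--260.

\bibitem{KL}
H. Koch, J. Lopes Dias,
\textit{Renormalization of Diophantine skew flows, with applications to
the reducibility problem},
Discrete Contin. Dyn. Syst. \textbf{21} (2008), 477--500.

\bibitem{Si}
B. Simon,
\textit{Bounded eigenfunctions and absolutely continuous spectra for
one-dimensional Schr\"odinger operators},
Proc. Amer. Math. Soc. \textbf{124} (1996), 3361--3369.

\bibitem{St}
E.M. Stein,
\textit{Harmonic analysis: real-variable methods, orthogonality, and
oscillatory integrals},
Princeton University Press, Princeton, 1993.

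\bibitem{YZ}
J. You, Q. Zhou,
\textit{Embedding of analytic quasi-periodic cocycles into analytic
quasi-periodic linear systems and its applications},
Comm. Math. Phys. \textbf{323} (2013), 975--1005.

\end{thebibliography}
\end{document}
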